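# Effective algebraic extensions of groups of birational transformations

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $D$ be an open subset of an irreducible complex projective variety $V$, and let $G$ be a group of automorphisms of $D$ which extend to birational self-maps of $V$. One would like to change $V$ birationally so that $G$ becomes a subgroup of an algebraic group acting regularly. Huckleberry and Zaitsev proved that this can be done for Lie groups with finitely many components ([16], Theorem 1). They deduced it from a general criterion: it can be done exactly when the degree is bounded on $G$ ([16], Theorem 3). The criterion rests on Weil's regularization theorem [20]; see [10] and [21] for later treatments.

The hypothesis of this criterion concerns every element of $G$, and its conclusion says nothing about the size of the new model. We make both ends effective. First, it suffices to know that the degree is at most $k$ on words of length $k^N$ in a generating set. This set may be infinite, and $N$ depends only on $V$. Secondly, a group of maps of degree at most $k$ is regularized by a map of degree at most $Ck$. This order of magnitude is optimal.

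The closest earlier results concern slow degree growth. Urech [19] showed that the degrees in an unbounded finitely generated group of polynomial automorphisms of $\mathbb C^n$ grow at least like $r^{1/n}$ in the word length $r$. For a single birational map of $\mathbb P^n$, Cantat and Xie ([11], Theorem C) gave a lower bound valid for every $r$ and depending only on $n$ and the degree of the map. It grows more slowly than every iterated logarithm. Over $\mathbb C$, we replace it by a fixed power of $r$, for arbitrary groups. For upper bounds on degree sequences see Hu [15].

Our method is adjunction, in the tradition of Noether, Fano and Sarkisov, and it depends on the boundedness theorems of Birkar [2–5]. The induction in section 4 adapts the approach to rationally connected Calabi–Yau pairs through towers of Fano type fibrations used in [5]. The principle that an almost invariant class forces an invariant structure is familiar for surfaces from Blanc and Cantat [7]. We also use Maurey's sampling argument, and Lemma 7.1 is a local relative of the theorem of Bergman and Lenstra [1].

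## 2. Algebraic extensions

Put $n=\dim V$, fix a very ample divisor $H_V$, and set $\deg g=g^*H_V\cdot H_V^{n-1}$. Boundedness of this degree is equivalent to boundedness of the degree of the graph, which is used in [16]. Generating sets $S$ are assumed to be symmetric and to contain the identity. We write $S^r$ for the set of products of $r$ elements of $S$.

**Definition 2.1** ([16]). An *algebraic extension* of a group $G$ of automorphisms of $D$ is given by a homomorphism of $G$ to an algebraic group, a regular action of that group on a variety $X$, and an equivariant birational map $V\dashrightarrow X$ which is biregular on $D$.

**Theorem 1.** *There is an integer $N$, depending only on $(V,H_V)$, with the following property. Let $G\subset\mathrm{Bir}(V)$ be generated by an arbitrary set $S$, and let $k\ge2$ be an integer. If $\deg g\le k$ for all $g\in S^{k^N}$, then $\deg g\le k^N$ for all $g\in G$. In particular, if $G$ acts on $D$ by automorphisms, it has an algebraic extension.*

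The last assertion follows from the first and [16], Theorem 3.

**Corollary 1.** *If $S$ generates a group of unbounded degree, then $\sup_{g\in S^r}\deg g\ge r^{1/N}$ for every $r\ge2^N$.*

**Definition 2.2.** A *projective regularization* of $G\subset \mathrm{Bir}(V)$ consists of a birational map $\psi\colon V\dashrightarrow X$ to a normal projective variety on which $G$ acts by automorphisms, and an ample divisor $A$ on $X$. We require that $|A|$ define a birational morphism and that $G$ preserve $A$ up to algebraic equivalence. Its *degree* is $\psi^*A\cdot H_V^{n-1}$.

The stabilizer of the class of $A$ in $\mathrm{Aut}(X)$ is then an algebraic group containing $G$.

**Theorem 2.** *There is a constant $C$, depending only on $(V,H_V)$, such that every group of birational maps of $V$ of degree at most $k$ has a projective regularization of degree at most $Ck$.*

If a resolution of $V$ has irregularity zero, then $|A|$ itself is invariant. In that case a map of degree at most $Ck$ conjugates $G$ to a group of projective transformations of the image (compare [16], Theorem 2).

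Theorem 1 also removes the Lie structure from Theorem 1 of [16].

**Theorem 3.** *Let a topological group $G$ act continuously on $D$ by birationally extendible automorphisms. If $G$ is a Baire space and all its open subgroups have finite index, then $G$ has an algebraic extension.*

**Remarks.**

1) The order $k$ in Theorem 2 is optimal. Consider the group of maps $(x,y)\mapsto(x,y+P(x))$ of $\mathbb P^2$ with $\deg P\le k$. An invariant class $A$ has the same degree on all curves $y=P(x)$, and some of these curves are lines. On the Hirzebruch surface $\mathbb F_k$ they are equivalent to the negative section plus $k$ fibres. Hence every projective regularization has degree at least $k$.

2) The difficulty in Theorem 2 lies in disconnected groups. Summing a divisor over the components multiplies its degree by their number, which is not bounded in terms of $k$. We do not assert that the map $\psi$ of Theorem 2 is biregular on $D$.

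3) The map $(x,y)\mapsto(x,xy)$ shows that words of length at least of order $k$ are needed in Theorem 1. We expect that length $Ck$ suffices, but we have not proved this. Our constants are not explicit.

The proofs are arranged as follows. In section 4 we show that a pair whose log canonical class is small on enough curves has a bounded model. In section 5 we apply this to an almost invariant integral divisor and obtain an invariant fibration with bounded Fano type fibres. Theorem 2 is proved in section 6, by rounding an invariant rational class along such fibrations. Theorem 1 is proved in section 7, where the fibration reduces it to a statement about matrices. Section 8 contains the proof of Theorem 3.

## 3. Divisors, curves and minimal models

Passing to a resolution changes degrees by bounded factors, so we assume that $V$ is smooth. The letter $C$ denotes constants depending only on $(V,H_V)$.

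*1. Divisors.* Let $\mathcal K$ be a finitely generated field over $\mathbb C$, and let $F\supset\mathbb C$ be a subfield which is algebraically closed in $\mathcal K$. Unless stated otherwise, $F=\mathbb C$. A *model* is a normal projective $F$-variety with function field $\mathcal K$. A *prime* is a prime divisor on some model, identified with its valuation. Thus working over $F$ means retaining only the primes trivial on $F$.

A *b-divisor* $R$ is a real function on primes whose trace $R_X$ on every model $X$ is a divisor. The canonical b-divisor is $\mathbf K$. A $\mathbb Q$-Cartier divisor on a model is identified with the b-divisor of its pullbacks. For a pair with log discrepancy function $a$ we then have $K_Y+\Delta=\mathbf K+1-a$.

An integral b-divisor is *free* if it is a base point free divisor on some model. It is *birational* if the quotients of its sections generate $\mathcal K$. We write $\approx$ for algebraic equivalence, and $M\preceq M'$ if $M'-M$ is pseudoeffective.

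We use the negativity lemma in this form: if $M$ is nef over $Y$ and $M_Y\le\Theta$, with $\Theta$ a $\mathbb Q$-Cartier divisor on $Y$, then $M\le\Theta$. We also use Siu's inequality $M\preceq d\,(M\cdot A^{d-1}/A^d)A$, for $M$ nef and $A$ nef and big in dimension $d$.

*2. Curves.* A *generic curve* $\gamma$ is the generic member of a covering family of curves. Formally, it is an embedding of $\mathcal K$ in the function field of a smooth projective curve over an algebraically closed field $\Omega\supset\mathbb C$. Its *field of constants* is $\mathcal K\cap\Omega$. It restricts to every subfield of $\mathcal K$.

A model $X$ is *adapted* to $\gamma$ if $\gamma$ meets no subvariety of $X$ of codimension two. All sufficiently high models are adapted, since a dominant rational map sends only finitely many divisors into codimension two. We put $R\cdot\gamma=R_X\cdot\gamma$ for adapted $X$. This number is nonnegative if $R$ is effective or pseudoeffective.

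**Definition 3.1.** A generic curve is a *test curve* if $\mathbf K_{\mathcal K'}\cdot\gamma\le-1$ for every intermediate field $\mathbb C\subset\mathcal K'\subset\mathcal K$ not contained in $\Omega$.

For $\mathcal K\subset\mathbb C(V)$, let $\deg R$ be the intersection of $R$ with the generic curve of class $H_V^{n-1}$. The degree of a function is that of its polar divisor. We have
$$M\preceq C\deg(M)H_V\quad\text{for nef }M,\qquad \deg K_X\le C\quad\text{for smooth models }X.\tag{3.1}$$
The second inequality holds because $K_X$ pulls back to a subsheaf of an exterior power of $\Omega^1_V$. By the first, intersection numbers of nef divisors on $\mathcal K$ are at most $C$ times the product of their degrees.

**Lemma 3.1.** *Let $x_1,\dots,x_d$ be a transcendence basis of $\mathcal K\subset\mathbb C(V)$ containing one of $F$. Let $u_1,\dots,u_s\in\mathcal K$ be linearly independent over $F$, and let $u_0=\sum c_ju_j$ with $c_j\in F$. Then $\deg c_j\le C_s(1+\sum\deg u_i+\sum\deg x_i)$, where $C_s$ depends only on $V$ and $s$.*

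**Proof.** The field $F$ is the field of constants of the derivations $\partial/\partial x_i$ with $x_i\notin F$. Hence some generalized Wronskian of $u_1,\dots,u_s$, involving derivatives of order less than $s$, is nonzero. Fix a basis of derivations of $\mathbb C(V)$. By Cramer's rule, $c_j$ is obtained from the $u_i$ and $x_i$ by boundedly many field operations and applications of these derivations. Each step increases degrees at most linearly. **QED**

*3. The rational quotient.* Let $\mathcal K_0\subset\mathbb C(V)$ be the field of the base of the maximal rationally connected fibration. This base is not uniruled [13]. It therefore has a $\mathbb Q$-factorial terminal model $X_0$ all of whose birational self-maps are isomorphisms in codimension one ([18], §4). Fix an ample divisor $H_0$ on $X_0$ such that every divisor algebraically equivalent to it is free.

Every field $\mathcal K$ between $\mathcal K_0$ and $\mathbb C(V)$ is rationally connected over $\mathcal K_0$. Its automorphisms therefore preserve $\mathcal K_0$, and its $\mathrm{Pic}^0$ is that of $X_0$.

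If $\mathcal K\neq\mathcal K_0$, a fixed family of very free rational curves in the fibres of $V\dashrightarrow X_0$ has degree at most $-2$ on $\mathbf K_{\mathcal K}$. Hence, for nef $L$ and $\tau>0$,
$$\tau\mathbf K+L\ \text{ pseudoeffective}\quad\Longrightarrow\quad\tau\le C\deg L.\tag{3.2}$$

*4. Results from birational geometry.* The results of [6] apply over our fields $F$ by spreading out. Those of [2–5] are applied after extension to $\overline F$. In (B1)–(B3), bounds depend only on the dimension, on $\varepsilon$ and on the stated volume bound.

**(M)** [6]. Let $M$ be a positive multiple of a big free b-divisor, with $\mathbf K+M$ pseudoeffective. On a smooth model choose a general boundary equivalent to $M$ with small coefficients, and run the minimal model program. The result is a $\mathbb Q$-factorial $\frac12$-lc pair $(Y,\Delta)$ with $\Delta$ big and $P=K_Y+\Delta$ semiample. Moreover $\mathbf K+M$ is equivalent to $P+\beta$, where $\beta\ge\max(0,a-1)$ vanishes exactly at the primes of $Y$. Every effective b-divisor equivalent to $\mathbf K+M$ is at least $\beta$.

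We also use [6], Corollary 1.4.3: the exceptional primes of log discrepancy at most one of a klt pair, or any subset of them, can be extracted on a $\mathbb Q$-factorial model.

**(B1)** ([4], Theorems 1.2–1.4 and §4; [2] if $Z$ is a point). Let $(X,B)$ be projective and $\varepsilon$-lc, and let $\pi\colon X\to Z$ be a contraction, possibly birational, with $-K_X$ big over $Z$. Suppose that $K_X+B\sim_{\mathbb Q}\theta\pi^*H_Z$, where $0\le\theta\le\frac12$ and $H_Z$ is very ample of bounded volume. Then the pairs $(X,\pi^*H_Z)$ are bounded. If $-K_X$ is ample over $Z$, then $H=p(q\pi^*H_Z-K_X)$ is very ample of bounded volume for some bounded positive integers $p,q$. In that case every effective $E\sim_{\mathbb Q}H$ satisfies $E\le c\,a_{X,B}$, with $c$ bounded.

**(B2)** ([5], Theorem 1.1). Let $(X,B)$ be $\varepsilon$-lc, and let $\pi\colon X\to Z$ be a contraction with $-K_X$ big over $Z$ and $K_X+B\sim_{\mathbb Q}\pi^*T$. Then the generalized pair given by the canonical bundle formula is $\delta$-lc, with $\delta>0$ bounded below.

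If $T$ is ample, we add it to the moduli part and choose a general representative. This gives a $\frac\delta2$-lc pair $(Z,\Delta_Z)$ with $K_Z+\Delta_Z\sim_{\mathbb Q}2T$. Its log discrepancies satisfy $m_va_Z(w)\le a_{X,B}(v)$ whenever the prime $v$ restricts to $m_vw$.

**(B3)** ([3], Theorem 1.1). If $Z$ is projective and $\varepsilon$-lc, and $T$ is a nef and big integral Weil divisor with $K_Z\preceq T$, then a bounded multiple of $T$ is birational.

**(V1)** ([17], Variant 1.6). Let $(X,\Delta)$ be a projective lc pair, $\pi\colon X\to Z$ a morphism to a projective variety, and $A$ an ample free divisor on $Z$. Then $\pi_*\mathcal O(p(K_X+\Delta))\otimes\mathcal O(qA)$ is globally generated whenever $p(K_X+\Delta)$ is Cartier and $q\ge p(\dim Z+1)$.

**(V2)** ([12], Theorem 3.1, with Nadel vanishing). There is a constant $c_d$ with the following property. Let $M$ be a nef $\mathbb Q$-divisor on a smooth projective $d$-fold $X$, with $M^{\dim W}\cdot W\ge c_d^{\dim W}$ for all subvarieties $W$ through a very general point. Then $K_X+E$ is birational for every integral $E\succeq M$.

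From now on we consider sequences of data and suppress the index. The symbols $O(1)$ and $o(1)$ and the word "bounded" refer to the sequence. We pass to subsequences without mention.

## 4. Bounded models

**Proposition 4.1.** *Fix $d$ and $\varepsilon>0$. Consider a sequence of $d$-dimensional projective $\varepsilon$-lc pairs $(Y,\Delta)$ over fields $F$, with rational boundaries, log discrepancy $a$, and $P=K_Y+\Delta$ nef. Let $\beta\ge\max(0,a-1)$ be a b-divisor with $\beta_Y=0$. Suppose that $(P+\beta)\cdot\gamma=o(1)$ uniformly for a finite set of test curves whose fields of constants have intersection $F$.*

*Then there are a model $Y'$ with $K_{Y'}$ $\mathbb Q$-Cartier and a very ample divisor $H\succeq-K_{Y'}$ of bounded volume such that:*

1) *$\beta_{Y'}\le\Theta$ for an effective $\Theta\sim_{\mathbb Q}o(1)H$;*
2) *$P\preceq o(1)H$;*
3) *every effective $\mathbb Q$-Cartier b-divisor $E\preceq H$ satisfies $E\le O(1)\,a$.*

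**Proof.** We use induction on $d$. For $d=0$ take $H=0$. Let $d>0$, and let $\eta=o(1)$ be a positive upper bound for the numbers $(P+\beta)\cdot\gamma$.

*1. A fibration.* Extract the exceptional primes with $\beta(v)<\sqrt\eta\,(1-a(v))$. We obtain a $\mathbb Q$-factorial crepant pair $(Y_1,\Delta_1)$ with $\beta_{Y_1}\le\sqrt\eta\,\Delta_1$. For $v$ exceptional over $Y_1$,
$$1-a_{Y_1,0}(v)\le1-a(v)\le\beta(v)/\sqrt\eta .$$
Hence $K_{Y_1}\cdot\gamma\le\mathbf K\cdot\gamma+\sqrt\eta\le-\frac12$ for each nonconstant curve $\gamma$ in our set.

Adding a sufficiently small effective ample divisor, we may assume that $\Delta_1$ is big. This increases $P$ and decreases $a$, so it only strengthens the conclusion.

Let $t\le1$ be the least number with $K_{Y_1}+t\Delta_1$ pseudoeffective. From $0\le tP\cdot\gamma+(1-t)K_{Y_1}\cdot\gamma$ we get $t=1-o(1)$. Let $(Y_2,B)$ be a minimal model of $(Y_1,t\Delta_1)$, with log discrepancy $a_2$. By [6] there is a contraction $\pi\colon Y_2\to Z$ such that $K_{Y_2}+B$ is equivalent to $\pi^*T$ with $T$ ample. Minimality of $t$ gives $\dim Z<d$, and restriction to a general fibre shows that $t$ is rational.

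The b-divisor $Q=a_2-a$ is effective and $\mathbb Q$-Cartier, and
$$P\sim_{\mathbb Q}\pi^*T+Q,\qquad(\beta+Q)_{Y_2}\le o(1)B.\tag{4.1}$$
Let $\beta_2$ be $\beta+Q$ with its coefficients on $Y_2$ replaced by zero. Then $\beta_2\ge a_2-1$.

*2. The base.* Take $(Z,\Delta_Z)$ from (B2). Put $\beta_Z(w)=\inf\beta_2(v)/m_v$, where $v$ runs over the primes above $w$. Then $\beta_Z$ vanishes on $Z$, and $\beta_Z\ge\max(0,a_Z-1)$. Also $(T+\beta_Z)\cdot\gamma\le(P+\beta)\cdot\gamma$. The induction hypothesis, applied to the restricted test curves, gives $Z'$, $H_Z$ and $\Theta_Z$.

Enlarge $\Theta_Z$ slightly so that $\beta_Z(w)<\Theta_Z(w)$ at the finitely many primes of $Z'$ which are not on $Z$. Above each of these choose one prime $v$ with $\beta_2(v)\le(\pi^*\Theta_Z)(v)$. Let $\mathcal S$ consist of the chosen primes together with all primes of $Y_2$ which dominate $Z$ or a prime common to $Z$ and $Z'$.

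By 1) and 2) on the base, there is a $\mathbb Q$-Cartier b-divisor $U\ge\Theta_Z$ with $T+U\sim_{\mathbb Q}\theta H_Z$ and $\theta=o(1)$. By 3) on the base and (B2),
$$a_3:=a_2-\pi^*U\ge a_2/2 .$$
Moreover $a_3\le1$ on $\mathcal S$, and $\mathbf K+1-a_3\sim_{\mathbb Q}\theta\pi^*H_Z$.

*3. Lifting.* Take a log resolution $W$ over $Y_2$ and $Z'$ which contains $\mathcal S$, and let $B_W$ be the trace of $1-a_3$. Choose $J\ge0$, supported exactly on the primes of $W$ outside $\mathcal S$, such that $B_W+J$ has coefficients in $(0,1)$ along $J$. Then $(W,B_W+J)$ is klt, its boundary is big over $Z'$, and its log canonical class is equivalent to $J$ over $Z'$.

A local section of the direct image of a multiple of $J$ is regular on the generic fibre of $Y_2\to Z$, so it is a function on the base. It is regular there because $\mathcal S$ contains a prime above every prime of $Z'$. Thus these direct images equal $\mathcal O_{Z'}$. On a minimal model over $Z'$ the divisor $J$ becomes relatively semiample, and so it becomes zero.

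Now pass to the relative anticanonical model $Y'\to Z'$. Its primes lie in $\mathcal S$, and it carries a pair $(Y',B')$ with log discrepancy $a_3$. By (B1) there is a very ample $H$ of bounded volume satisfying 3) with $a_3$ in place of $a$. After doubling $H$, each of $B'$, $\pi^*H_Z$ and $-K_{Y'}$ is $\preceq H$.

*4. The estimates.* By (4.1) and the choice of $\mathcal S$,
$$(\beta+Q)_{Y'}\le o(1)B'+\pi^*\Theta_Z\le\Theta$$
for some effective $\Theta\sim_{\mathbb Q}o(1)H$. This gives 1).

The b-divisor $Q-\pi^*U\sim_{\mathbb Q}P-\theta\pi^*H_Z$ is nef over $Y'$. By the negativity lemma it is at most $\Theta$, which gives 2). Finally,
$$a=a_3-(Q-\pi^*U)\ge a_3-\Theta\ge a_3/2,$$
which gives 3). **QED**

## 5. Invariant fibrations

**Proposition 5.1.** *Consider a sequence of fields $\mathcal K_0\subsetneq\mathcal K\subset\mathbb C(V)$, groups $G=\langle S\rangle$ of $\mathbb C$-automorphisms of $\mathcal K$, and free birational b-divisors $L_0$. Suppose that $\deg gL_0\le k$ for $g\in S^r$. Let $m$ be integers with $m\to\infty$ and $\log r/\log(km)\to\infty$.*

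*Then there are a sum $L$ of $O(m)$ translates $gL_0$ with $g\in S^r$, an integer $\tau>0$, an effective b-divisor $R\sim\tau\mathbf K+L$, a field $\mathcal K_0\subset F\subsetneq\mathcal K$ algebraically closed in $\mathcal K$, and a model $Y_F$ over $F$, with the following properties.*

1) *The quotients of sections of $R$ generate $F$. A prime trivial on $F$ has coefficient zero in $R$ exactly when it lies on $Y_F$.*
2) *The divisor $-K_{Y_F}$ is big, and the anticanonical model of $Y_F$ is bounded. For some bounded integers $c\ge l>0$, the b-divisor $cR-l\mathbf K$ is birational.*
3) *A subgroup of bounded index in $G$ preserves $F$ and the set of primes of $Y_F$.*

Note that $cR-l\mathbf K\sim(c\tau-l)\mathbf K+cL$. By (3.1) and (3.2), the degrees of $gR$ and $c\,gR-l\mathbf K$ are therefore $O(\deg gL)$ for every automorphism $g$.

**Proof.** Let $d$ be the transcendence degree of $\mathcal K$.

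*1. An almost invariant divisor.* Put $u=\lfloor\sqrt r\rfloor$. For $0\le j\le u$, let $v_j$ be the supremum of $M^d$ over convex combinations $M$ of the $gL_0$ with $g\in S^{ju}$. Since $1\le v_j\le Ck^d$, some $j<u$ satisfies $v_{j+1}\le(1+o(1))v_j$.

Take a combination with $M^d\ge(1-o(1))v_j$, and draw $m$ translates independently according to its weights. Their sum $L$ has expected volume at least $m(m-1)\cdots(m-d+1)M^d$. We may therefore choose $L$ with $(L/m)^d\ge(1-o(1))v_j$.

For $g\in S^u$ it follows that $(L+gL)^d\le(1+o(1))2^dL^d$. All mixed products of $L$ and $gL$ are at least $L^d$, by the Khovanskii–Teissier inequalities, so all equal $(1+o(1))L^d$.

For nef classes $\xi,\xi'$ of volume one with $\xi^{d-1}\cdot\xi'=b^{d-1}$, Diskant's inequality ([8], Theorem F) gives $(b-(b^d-1)^{1/d})\xi'\preceq\xi$. The case $d=1$ being trivial, we obtain
$$gL\preceq(1+o(1))L\qquad\text{uniformly for }g\in S^u.\tag{5.1}$$

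*2. The fibration and its curves.* Let $\tau$ be the largest number with $\tau\mathbf K+L$ pseudoeffective. It is finite by (3.2). Applying (M) to $L/\tau$ gives a pair $(Y,B)$ and a contraction $\pi\colon Y\to Z$, with $\dim Z<d$ and $K_Y+B$ equivalent to $\pi^*T$ for an ample $T$.

Put $F=\mathbb C(Z)$ and let $Y_F$ be the generic fibre. It is of Fano type, hence rationally connected, so $F\supset\mathcal K_0$. By (B1), both $Y_F$ and its anticanonical model $Y^{ac}$ are bounded.

We claim that for each $\phi\in\mathcal K\setminus F$ there is a test curve $\gamma$, constant on $F$ but not on $\phi$, with
$$(\tau\mathbf K+L)\cdot\gamma=0,\qquad-\mathbf K\cdot\gamma=O(1).\tag{5.2}$$

Run the minimal model program over $Z$ for minus the polar divisor of $\phi$. It ends with a Mori fibre space $Y_0$ on whose fibres $\phi$ is not constant. The geometric generic fibre $\Psi$ is a $\frac12$-lc Fano variety. Let $\gamma$ be the generic complete intersection curve for a bounded very ample multiple of $-K_\Psi$. The model $Y_0$ is adapted to $\gamma$, which gives (5.2).

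Every nonzero subsheaf of $\Omega^{[1]}_\Psi$ has negative degree. To see this, note that the maximal destabilizing subsheaf is defined on the generic fibre, which is $\mathbb Q$-factorial of Picard number one. Its determinant is therefore proportional to $K_\Psi$. It is not ample, by Bogomolov–Sommese vanishing ([14], Theorem 7.2). If it were numerically trivial it would be torsion. The associated cyclic cover would then be a klt Fano variety with a nonzero reflexive form of positive degree, contrary to [14], Theorem 5.1.

On the smooth locus, $\Omega^1_{Y_0}|_\Psi$ is an extension of $\Omega^1_\Psi$ by a trivial sheaf. The cotangent sheaf of a smooth model of a subfield pulls back to a subsheaf of this extension. Its image in $\Omega^1_\Psi$ is nonzero unless the subfield is constant on $\gamma$, and then its degree is a negative integer. This proves the claim.

By (5.2), $\tau$ is rational with bounded denominator. Replacing $L$ and $\tau$ by the same bounded multiple, we make $\tau$ an integer.

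*3. Proof of 1).* The divisor $\tau K_Y+L_Y$ is torsion on $Y_F$, of bounded order because $Y_F$ is bounded. A bounded multiple is thus linearly equivalent to a vertical integral divisor, necessarily of the form $\pi^*T'$.

By (B2) the multiplicities of the fibres of $\pi$ over the primes of $Z$ are bounded. After taking another bounded multiple, $T'$ is integral and $T'\succeq2T$. Apply (B3) on a small $\mathbb Q$-factorialization of $Z$, where $K_Z\preceq2T$. After a further bounded rescaling of $L$ and $\tau$, the quotients of sections of $\tau\mathbf K+L$ generate $F$. Let $R$ be the divisor of one nonzero section. It has zero trace on $Y_F$, and by (M) it is positive at all primes not on $Y$.

*4. Proof of 2).* Let $A$ be the free part of $|R|$. Take a sufficiently high smooth model $X$, with $B\sim_{\mathbb Q}L/\tau$ general on it. Let $E$ be the sum of the primes of $X$ which are trivial on $F$ and not on $Y_F$. We may assume that $B+E$ has simple normal crossings. By 1), $E\le R_X$.

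By (B1), $(Y^{ac},(1+\delta)B)$ is klt for a fixed rational $\delta\in(0,1)$. A prime of $Y_F$ contracted on $Y^{ac}$ has log discrepancy one for $(Y^{ac},B)$ and at most one for $(Y^{ac},0)$. Its log discrepancy for $(Y^{ac},(1+\delta)B)$ is therefore one. Put $\Delta=(1+\delta)B+E$. It follows that the sections of multiples of $K_X+\Delta$ over $F$ are exactly those of the corresponding multiples of $-\delta K_{Y^{ac}}$.

Apply (V1) to the map defined by $|A|$. We obtain a nef $\mathbb Q$-Cartier b-divisor $M_1\preceq K_X+\Delta+dA$ which equals $-\delta K_{Y^{ac}}$ over $F$. A bounded multiple of $-K_{Y^{ac}}$ is very ample, and $A$ is birational on $F$. Hence the degree of $M_1+A$ on every subvariety through a very general point is bounded away from zero.

Since $K_X+\Delta\sim_{\mathbb Q}-\delta K_X+(1+\delta)R_X/\tau+E$, we have
$$M_1+A\preceq-\delta\mathbf K+(d+4)R$$
on sufficiently high smooth models. Applying (V2) to a bounded multiple of the right side proves 2).

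*5. A model containing all translates.* The fields $\bigcap_{g\in S^j}gF$ are algebraically closed in $\mathcal K$. They therefore stabilize, for some $j\le d$, at a $G$-invariant field $F'$. For the rest of the proof we work over $F'$.

By (5.1) there are a rational multiple $M=(1+o(1))L/\tau$ and, for $g\in S^u$, effective b-divisors $E_g\sim_{\mathbb Q}M-gL/\tau$. They satisfy $E_g\preceq o(1)M$. Write $\mathbf K+M\sim_{\mathbb Q}P+\beta$ as in (M), with log discrepancy $a$.

Finitely many translates, by elements of $S^d$, of the curves (5.2) have fields of constants with intersection $F'$. By (5.1), $\mathbf K+M$ has degree $o(1)$ on them. Proposition 4.1 gives $Y'$, $H$ and $\Theta$.

Choose a $\mathbb Q$-Cartier b-divisor $U\ge\Theta$ with $P+U\sim_{\mathbb Q}\theta H$ and $\theta=o(1)$. Then $a'=a-U\ge a/2$ is at most one on $Y'$. It is thus the log discrepancy of a pair $(Y',B')$ with $K_{Y'}+B'\sim_{\mathbb Q}\theta H$. The negativity lemma gives
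$$M\preceq\theta H-K_{Y'}\preceq2H.$$

Let $\mathcal Y$ be the set of primes of the minimal model of $\mathbf K+L/\tau$ over $F'$. Its members trivial on $F$ are the primes of $Y_F$. Put $\mathcal S=\bigcup_{g\in S^u}g\mathcal Y$. For $v\in g\mathcal Y$, some effective representative of $\mathbf K+gL/\tau$ has coefficient zero at $v$. Therefore
$$\beta(v)\le E_g(v)\le o(1)a(v)\le o(1)(1+\beta(v)).$$
Thus $a'\le a\le1+o(1)$ on $\mathcal S$.

Choose an effective $\Theta_1\sim_{\mathbb Q}O(1)H$ which is at least the sum of $B'$ and a hypersurface section containing $\mathrm{Sing}\,Y'$. If $v\in\mathcal S$ is exceptional over $Y'$, then $\Theta_1(v)\ge\frac12$. Indeed, either its centre lies in $\mathrm{Sing}\,Y'$, or $B'(v)\ge2-a'(v)$.

For a small fixed rational $\lambda>0$, the pair $(Y',B'+\lambda\Theta_1)$ is therefore $\frac18$-lc and has log discrepancy at most one on $\mathcal S$. Extracting these primes and applying (B1), we obtain a model $Y^\sharp$ containing $\mathcal S$, such that $(Y^\sharp,H)$ is bounded.

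*6. Proof of 3).* The fibrations defined by the fields $gF$ have rationally connected fibres, so the Albanese map over $F'$ is constant. The group $\mathrm{Cl}(\mathcal S)$ of divisors on $\mathcal S$, modulo principal divisors and torsion, is thus a lattice of bounded rank.

For $g\in S^u$ we have $gL\preceq2\tau H$. On a bounded resolution of $Y^\sharp$ the traces of these divisors are effective of degree $O(\tau)$. They therefore have at most $(km)^{O(1)}<u$ classes in $\mathrm{Cl}(\mathcal S)$.

The class of $gL$ determines the pair $(gF,g\mathcal Y)$. Indeed, since $\mathcal S\supset g\mathcal Y$, the sections over $F'$ of multiples of $\tau\mathbf K+gL$ are defined by their conditions on $\mathcal S$ alone. Their quotients generate $gF$, and $g\mathcal Y$ is the complement in $\mathcal S$ of their stable fixed part.

If the images of a point under $S^u$ number fewer than $u$, they form its whole orbit. Applying this to $\mathcal Y$, we see that $\mathcal S$ is $G$-invariant. Applying it next to the class of $L$ in $\mathrm{Cl}(\mathcal S)$, we see that this class has a finite orbit. The orbit has bounded size, by Minkowski's bound for finite groups of integral matrices. The stabilizer of the class preserves $F$ and $\mathcal Y$. **QED**

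## 6. Regularization for bounded degree

Theorem 2 follows from the next statement, which we shall also need for subfields.

**Proposition 6.1.** *Let $G$ act by $\mathbb C$-automorphisms on a field $\mathcal K$ between $\mathcal K_0$ and $\mathbb C(V)$. Let $L_1$ be free and birational, with $\deg g(L_1+H_0)\le k$ for all $g\in G$. Then there is a free birational b-divisor $A$ with $\deg A\le Ck$ and $gA\approx A$ for all $g\in G$.*

For Theorem 2 take $\mathcal K=\mathbb C(V)$ and $L_1=H_V$, and let $X$ be the normalization of the image of $|A|$. Numerically equivalent free divisors contract the same curves, so $G$ acts on $X$ by automorphisms.

Suppose that the proposition fails. Take a sequence of examples having no such $A$ of degree at most $\omega k$, where $\omega\to\infty$. Put $m=\lfloor\log\omega\rfloor$.

By the regularization theorem ([20], [16], [21]) and [10], $G$ acts through a Zariski dense subgroup of an algebraic group $\tilde G$, which acts regularly on a smooth projective model $X_1$. There is a finite subgroup $\Phi$ with $\tilde G=\tilde G^0\Phi$ [9].

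Translate the generic curve defining $\deg$ by the generic point of each component of $\tilde G$, and let $\bar\gamma$ be the formal average of the resulting curves. For a Cartier b-divisor $E$, the number $E\cdot\bar\gamma$ is the average over the components of the general value of $\deg gE$. It is $\tilde G$-invariant.

We call $E$ *admissible* if $E\cdot\bar\gamma\le km^{O(1)}$. A function is admissible if its polar divisor is. Thus $L_1$, $H_0$ and the canonical divisors of all subfields are admissible. A bar over a divisor denotes its average over $\Phi$.

**Lemma 6.1.** *Let $\Phi$ be any finite subgroup of $\tilde G$. Let $\mathcal K'$ be a $\Phi$-invariant field between $\mathcal K_0$ and $\mathcal K$ which has an admissible free birational b-divisor $A'$. Let $X$ be a smooth $\Phi$-equivariant model of $\mathcal K'$ adapted to $\bar\gamma$.*

*For every admissible effective integral divisor $\Sigma$ on $X$, there is an admissible integral divisor $E\succeq\overline\Sigma$ with $gE\approx E$ for all $g\in\Phi$.*

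**Proof.** We use induction on $d=\dim X$, the case $d=0$ being trivial. We may pass to higher equivariant models and push the answer down. We may also pass to a subgroup of bounded index and sum the answer over cosets.

By redistributing coefficients within each orbit, we can write
$$\overline\Sigma=\lfloor\overline\Sigma\rfloor+\overline{\Sigma_1}\tag{6.1}$$
with $\Sigma_1$ reduced and supported on the same orbits. So assume that $\Sigma$ is reduced and, after blowing up, smooth.

*1. Reduction to a free divisor.* Sections of $A'$ define a generically finite morphism $X\to\mathbb P^d$. Its ramification divisor lies in $|K_X+(d+1)A'|$ and contains the contracted components of $\Sigma$.

Let $\Sigma_2$ be the sum of the other components. On each of them $K_{\Sigma_2}+(d+1)A'$ has a nonzero section. By Kawamata–Viehweg vanishing these lift to a section of $K_X+\Sigma_2+(d+1)A'$. Dividing by the equation of the ramification divisor gives an admissible function $\phi$ with poles along $\Sigma_2$.

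Let $L_0$ be the sum of $(d+1)A'$ and the polar b-divisor of $\phi$. It is admissible, free and birational, and $\Sigma\preceq K_X+(L_0)_X$. It suffices to prove the assertion for $L_0$ in place of $\Sigma$.

*2. The case $\mathcal K'=\mathcal K_0$.* By Minkowski's bound we may assume that $\Phi$ acts trivially on the divisor classes of $X_0$ modulo $\approx$. Then $gL_0\approx L_0+E_g$, with a unique integral $E_g$ exceptional over $X_0$. Since $E_{hg}=E_h+hE_g$, the b-divisor $E=L_0+\max_{g\in\Phi}E_g$ has invariant class. Also $E\ge L_0$.

For $h\in\tilde G$, the nef b-divisors $h(L_0+E_g)$ all have trace $(hL_0)_{X_0}$. By the negativity lemma, $hE\preceq C\deg(hL_0)H_0$. Hence $E$ is admissible.

*3. The case $\mathcal K'\ne\mathcal K_0$.* Apply Proposition 5.1 with $S=\Phi$ and $r$ sufficiently large. The average $\overline L$ is a positive integral multiple of $\overline{L_0}$, so it suffices to treat $L$. We may assume that $\Phi$ preserves $F$ and the primes of $Y_F$.

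The b-divisors $L$, $R$ and $cR-l\mathbf K$ are admissible. The free part $A_F$ of $|R|$ is admissible and birational on $F$.

Let $e$ be the transcendence degree of $\mathcal K'/F$. Quotients of general sections of $cR-l\mathbf K$ give admissible generators $y_1,\dots,y_{e+1}$ of $\mathcal K'/F$. They satisfy an absolutely irreducible equation of bounded degree, which we may take monic of full degree in $y_{e+1}$. Its coefficients are admissible, by Lemma 3.1 applied to general translates.

Choose a smooth equivariant model $Z$ of $F$ adapted to $\bar\gamma$. We may assume that there are morphisms
$$\pi\colon X\to Z,\qquad f=(\pi,y_1,\dots,y_e)\colon X\to Z\times\mathbb P^e .$$
The ramification divisor $J$ of $f$ is admissible, because $-K_Z\preceq(\dim Z+1)A_F$.

The reducible forms of a given degree are a closed set, so some polynomial of bounded degree vanishes on them but not on our equation. Let $\Delta_Z$ be the sum of the zero divisor of its value and the polar divisors of the coefficients. It is admissible. At a prime $w$ of $Z$ outside $\Delta_Z$ the equation remains irreducible, so exactly one prime of $X$ dominates $w\times\mathbb P^e$.

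Put $\Xi=R_X+J+\pi^*\Delta_Z$. A vertical prime $v$ outside $\Xi$ is not contracted by $f$. It lies with multiplicity one over a prime $w$ of $Z$, and it is the only prime outside $\Xi$ dominating $w$. Every other prime $v'$ dominating $w$ is contracted by $f$, and so has coefficient at least $\max(1,m_{v'}-1)$ in $J$. Let $J_w$ be the part of $J$ dominating $w$. Since $Z$ is adapted,
$$w\cdot\bar\gamma\le v\cdot\bar\gamma+2J_w\cdot\bar\gamma.\tag{6.2}$$

*4. Rounding.* Call a $\Phi$-orbit of primes of $X$ *special* if at least half of its members lie in $\Xi$. Write $R_X=R'+R''$, where $R'$ is the part supported on special orbits. Then $\lceil\overline{R'}\rceil$ is invariant, and its intersection with $\bar\gamma$ is at most $(R_X+2\Xi)\cdot\bar\gamma$.

The horizontal support of $R_X$ is invariant by Proposition 5.1, so $R''$ is vertical. Write $\overline{R''}=\lfloor\overline{R''}\rfloor+\overline{R_1}$ as in (6.1). Put $\Sigma_Z=\sum_{v\subset R_1}\pi(v)$, so that $R_1\le\pi^*\Sigma_Z$. By invariance of $\bar\gamma$ and (6.2),
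$$\Sigma_Z\cdot\bar\gamma\le2\sum_{v\not\subset\Xi}\overline{R_1}(v)\,\pi(v)\cdot\bar\gamma\le2R_1\cdot\bar\gamma+4J\cdot\bar\gamma .$$
Thus $\Sigma_Z$ is admissible, and induction gives an admissible $E_Z\succeq\overline{\Sigma_Z}$ with invariant class. Put
$$E=-\tau K_X+\lceil\overline{R'}\rceil+\lfloor\overline{R''}\rfloor+\pi^*E_Z .$$
Its class is invariant and $E\succeq\overline L$. It is admissible because $-\tau K_X\sim L-R_X\le L$. **QED**

**Proof of Proposition 6.1.** The lemma gives an admissible integral $E\succeq\overline{L_1}$ with $\Phi$-invariant class. The nef divisor $\overline{L_1}$ has degree at least one on every subvariety through a general point. By (V2), $E_1=K_X+c'E$ is birational for a bounded integer $c'$. It remains to remove the base locus equivariantly.

Call a b-divisor *stably free* if every Cartier b-divisor algebraically equivalent to it is free. The maximum of finitely many stably free b-divisors is stably free.

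The $\tilde G$-orbit of the class of $H_0$ on $X_0$ is finite, hence of bounded size, and its stabilizer acts on $X_0$ by automorphisms. Summing over this orbit gives an admissible, stably free $A_0$ with $\tilde G$-invariant class.

Let $I$ be the fixed b-divisor of $|E_1|$, and put
$$A_1=E_1+A_0-\min_{g\in\Phi}gI .$$
This b-divisor is admissible, birational and stably free, and its class is $\Phi$-invariant.

Write $A_1=(A_1)_{X_1}-I_1$, where $I_1$ is the b-divisor of the base ideal on $X_1$. Then $I_1$ is $\Phi$-invariant, and the class of $(A_1)_{X_1}$ is $\tilde G$-invariant. Put
$$A=(A_1)_{X_1}-\min_{g\in\tilde G^0}gI_1 .$$
Finitely many $g$ suffice, by the Noetherian property of ideals. Hence $A$ is free and birational, and its class is $\tilde G$-invariant.

The curve defining $\deg$ meets only finitely many primes exceptional over $X_1$. At each of them the minimum is attained by a general $g\in\tilde G^0$. Therefore
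$$\deg A=\deg gA_1=A_1\cdot\bar\gamma\le km^{O(1)}<\omega k,$$
a contradiction. **QED**

## 7. Algebraic extensions from words of bounded length

Suppose that Theorem 1 fails. For every $N$ choose a counterexample $(S,k_N)$, and put $r=k_N^N$ and $k=k_N^{\lfloor\sqrt N\rfloor}$. Then
$$k\to\infty,\qquad\log r/\log k\to\infty,\qquad\deg g\le k\ \text{ for } g\in S^r.\tag{7.1}$$

We call numbers, divisors or functions *small* if they, or their degrees, are uniformly at most $k^{O(1)}$. We shall reach a contradiction by showing that the degrees of all elements of $G$ are small.

By (3.1), translates of small nef divisors by $S^r$ are small. A subgroup of index $j$ is generated by its intersection with $S^{2j}$. Hence (7.1) passes to subgroups of bounded index, and it suffices to prove smallness for such a subgroup.

**Lemma 7.1.** *Let $G$ act on a normal projective variety $Z$, preserving the numerical class of an ample Cartier divisor, and measure degrees on $Z$ by this divisor. Let $G$ act semilinearly on a $\mathbb C(Z)$-vector space with basis $y_1,\dots,y_s$, where $s$ is bounded. If the matrix entries of the elements of $S^r$ have small degree, then so do those of all elements of $G$.*

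**Proof.** Put $\Lambda=\bigoplus\mathcal O_Zy_i$. For $g\in S^r$ there is an effective divisor $\Sigma_g$ of degree at most $b=k^{O(1)}$ with
$$\Lambda(-\Sigma_g)\subset g\Lambda\subset\Lambda(\Sigma_g).$$

Consider pairs $(w,\lambda)$, where $w$ is a prime of $Z$ and $\lambda$ is an $\mathcal O_{Z,w}$-lattice. Let $e_g$ be the indicator function of the set of pairs $(w,(g\Lambda)_w)$. In the $\ell^2$ norm, $\|e_g-e_1\|^2\le2b$ for $g\in S^r$.

For a finitely supported probability measure $\mu$ on $S^j$, with $j\le r$, put $p=\sum\mu(g)e_g$. The variance $\sum\mu(g)\|e_g-p\|^2$ is at most $2b$. Replacing $\mu$ by $(\mu+h\mu)/2$, with $h\in S$, increases it by $\frac14\|p-hp\|^2$.

For some $j<r$, the supremum of the variance increases by at most $2b/r$ from $S^j$ to $S^{j+1}$. Choosing $\mu$ within $2b/r$ of this supremum on $S^j$, we obtain
$$\|p-hp\|\le\epsilon:=4\sqrt{b/r}\qquad\text{for all }h\in S.$$

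Put $q(w)=\max_\lambda p(w,\lambda)$. Then $|q(hw)-q(w)|\le\epsilon$ for $h\in S$, and $\sum_w(1-q(w))\deg w\le b$. The primes with $q(w)\le0.9$ therefore have total degree at most $10b$.

Since $b\epsilon\to0$, there is $t\in[0.7,0.8]$ such that $q$ takes no value in $(t,t+\epsilon]$. The set $\Xi=\{q\le t\}$ is then $G$-invariant, of total degree at most $10b$.

For $w\notin\Xi$, let $\Lambda^*_w$ be the unique lattice of mass greater than $0.7$. These lattices are permuted by $S$, because $0.7-\epsilon>\frac12$. Let $\delta_w$ be the least nonnegative integer with
$$\mathfrak m_w^{\delta_w}\Lambda_w\subset\Lambda^*_w\subset\mathfrak m_w^{-\delta_w}\Lambda_w.$$
Then $0.7\,\delta_w\le\sum_g\mu(g)\Sigma_g(w)$, so $\sum\delta_w\deg w\le2b$.

For $w\in\Xi$, consider the increasing lattices $\sum_{g\in S^j}(g\Lambda)_w$. For $j\le r$ they lie between $\Lambda_w$ and $\mathfrak m_w^{-b}\Lambda_w$. The total available length is at most $10sb^2<r$. At some step, therefore, none of them increases. At that step they are permuted by $S$, and we call them $\Lambda_w^*$.

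We have obtained a $G$-invariant reflexive sheaf $\Lambda^*$ with $\Lambda(-\Sigma)\subset\Lambda^*\subset\Lambda(\Sigma)$, where $\Sigma$ is effective of small degree. Hence $g\Lambda\subset\Lambda(\Sigma+g\Sigma)$ for every $g\in G$. **QED**

**Proof of Theorem 1.** We prove the following by induction on the transcendence degree. If an invariant field $\mathcal K$ between $\mathcal K_0$ and $\mathbb C(V)$ has a small free birational b-divisor $L_0$, then all $G$-translates of $L_0$ are small. The case $\mathcal K=\mathbb C(V)$, $L_0=H_V$ gives the required contradiction.

Suppose that $\mathcal K=\mathcal K_0$. The traces on $X_0$ of the $gL_0$, for $g\in S^r$, lie in $k^{O(1)}<r$ numerical classes. Since $G$ acts on the numerical classes of $X_0$, these form a whole orbit. The negativity lemma gives the assertion.

Otherwise apply Proposition 5.1 with $m=k$, and pass to the subgroup in 3). The free part of $|R|$ is small and birational on $F$, so by induction its translates are small. The same holds for $H_0$, by the case just treated and Siu's inequality.

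Proposition 6.1 now gives a model $Z$ of $F$ on which $G$ acts by automorphisms, with a small ample free divisor $A$ of invariant class. By (3.1) and Siu's inequality, a function in $F$ has small degree on $Z$ exactly when it has small degree on $V$.

Consider the rational $l$-anticanonical forms of $\mathcal K$ which are regular at the primes of $Y_F$. They form an $F$-vector space of bounded dimension, on which $G$ acts semilinearly. This space contains the sections of $cR-l\mathbf K$.

The $F$-span of all $G$-translates of these sections has a basis $y_1,\dots,y_s$ consisting of translates by words of bounded length. For $g\in S^r$, the function $gy_i/y_1$ is a quotient of two sections of a b-divisor $c\,g'R+c\,g''R-l\mathbf K$, with $g'L$ and $g''L$ small. Hence it is small.

By Lemma 3.1, the matrix entries of the elements of $S^r$ are small. By Lemma 7.1, so are those of all elements of $G$. (If $F=\mathbb C$, the entries are constants.) Consequently all the functions $g(y_i/y_1)$, for $g\in G$, are small.

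Let $M$ be the sum of $A$ and the polar b-divisors of the $y_i/y_1$. It is free and big, and all its translates are small. Siu's inequality gives $L_0\preceq k^{O(1)}M$, so all translates of $L_0$ are small as well. **QED**

## 8. The proof of Theorem 3

The degree of the graph is lower semicontinuous for locally uniform convergence on $D$ ([16], Lemma 5.1). By the Baire property it is bounded on a nonempty open subset of $G$. After translation, $\deg g\le k$ on a neighbourhood $U$ of the identity, for some integer $k\ge2$.

Choose a symmetric neighbourhood $S$ of the identity with $S^{k^N}\subset U$. By Theorem 1 the degree is bounded on the subgroup generated by $S$. This subgroup is open and hence of finite index, so the degree is bounded on $G$. Theorem 3 of [16], applied to the image of $G$ in $\mathrm{Aut}(D)$, gives the algebraic extension. **QED**
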